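\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Eulerian tours and the growth of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the free loop space of a simply connected, rationally hyperbolic finite complex has exponentially growing Betti numbers modulo every large prime $p$. Hence every bumpy metric on a closed, simply connected, rationally hyperbolic manifold has exponentially many closed geodesics. This proves Gromov's growth conjecture for bumpy metrics.

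The homology classes are sums over Eulerian tours of graphs with so many parallel edges that every unwanted term occurs a multiple of $p$ times.
\end{abstract}

\section{Introduction}
\noindent The algebraic argument occupies Sections 2--5, which need no knowledge of loop spaces or geodesics.

\subsection{Background}
\noindent Let $M$ be a closed Riemannian manifold, and let $\mathcal{N}(T)$ be the number of geometrically distinct closed geodesics of length at most $T$. The metric is \emph{bumpy} if all closed geodesics, iterates included, are nondegenerate. Bumpy metrics are $C^r$-generic for every $2\leq r\leq\infty$ \cite{Anosov}. For such a metric, Morse theory bounds $\mathcal{N}(T)$ from below in terms of the free loop space $LM$.

\begin{theorem}[Gromov \cite{Gromov}; see also Ballmann--Ziller \cite{BZ}]\label{ThmGromov}
Suppose $M$ is closed and simply connected, with a bumpy metric, and $F$ is a field. There are constants $u,v>0$ such that, for all large $T$, $$\mathcal{N}(T)\geq\frac{u}{T}\sum_{i\leq vT}\dim H_i(LM;F).$$
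\end{theorem}

\noindent Gromov expected exponential growth for most manifolds, and rational homotopy theory says what `most' should mean. A simply connected finite complex $X$ is \emph{rationally elliptic} if $\pi_\ast(X)\otimes\Q$ is finite-dimensional, and \emph{rationally hyperbolic} otherwise. Ellipticity is very restrictive. For example, $X$ is hyperbolic as soon as its Euler characteristic is negative, or its rational Betti numbers add up to more than $2^{\dim X}$ (\cite{FHT}, \S 32). Thus Gromov's conjecture takes the following form (see \cite{VP} and \cite{FOT}, Chapter 5).

\begin{question}\label{Q1}
If $M$ is a closed, simply connected, rationally hyperbolic manifold with a bumpy metric, does $\mathcal{N}(T)$ grow exponentially?
\end{question}

\noindent The usual approach is through a conjecture of Vigu\'e-Poirrier \cite{VP}:

\begin{question}\label{Q2}
If $X$ is rationally hyperbolic, does $\sum_{i\leq N}\dim H_i(LX;\Q)$ grow exponentially in $N$?
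\end{question}

\noindent This has been verified for wedges of spheres \cite{VP}, for most connected sums \cite{L1}, for coformal spaces \cite{L2}, and for further families with special cell or fibration structure \cite{FHT13}, \cite{HT}. For an arbitrary hyperbolic $X$, the best result we know of is that the Betti numbers of $LX$ are unbounded. That is due to Vigu\'e-Poirrier and Sullivan \cite{VS} over $\Q$, and to Halperin and Vigu\'e-Poirrier \cite{HV} in large characteristic. By dynamical methods, Contreras \cite{Contreras} obtained exponential growth of $\mathcal{N}(T)$ for a $C^2$-open and dense set of metrics, but this says nothing about a given bumpy metric.

We will answer Question \ref{Q1} affirmatively. Theorem \ref{ThmGromov} allows any field, and it turns out that Question \ref{Q2} becomes tractable when $\Q$ is replaced by $\F_p$. There are three steps:
\begin{enumerate}
\item build Hochschild cycles in characteristic $p$ by summing over the Eulerian tours of \emph{saturated} graphs;
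\item show that a definite proportion of these sums are cycles, by counting fixed vectors of a small nilpotent Lie algebra;
\item show that, for large $p$, the supply of edges grows at almost the same rate as the rational homotopy groups.
\end{enumerate}

\subsection{First results}
\noindent The first step already gives a large number of classes, and it is easy to state.

For large $p$, the cochains $C^\ast(X;\F_p)$ can be replaced by a finite-dimensional commutative differential graded algebra $A$. The cohomology of $LX$ is then the Hochschild homology $\HH(A)$. Let $Y$ be a basis for the generators of the minimal model of $A$, with degrees lowered by one, and let $D(n)$ be the number of elements of $Y$ of degree at most $n$.

\begin{proposition*}[Corollary \ref{CorWarm}]
For every $n\geq 1$, $$\sum_{i\leq 2pn^2D(n+1)}\dim\HH^i(A)\geq 2^{D(n+1)-D(n)}.$$
\end{proposition*}

\noindent If $D(n)$ grows exponentially, then for infinitely many $N$ this produces $\exp(cN/(\log N)^2)$ classes in degrees at most $N$. The rest of the work goes into removing the logarithms.

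\subsection{Graphs and tours}
\noindent Berman \cite{Berman} showed that the cyclic bar construction of any enriched category comes from a single presheaf on a category of directed graphs. The morphisms there \emph{bypass} a path by one edge, and the value of the presheaf on a nonempty graph is a union of circles, one for each Eulerian tour. His calculation rests on a count in two ways: one may choose a graph and then a tour of it, or choose a cyclically ordered set of edges and then label it.

Our Hochschild cycles can be described in similar terms. Rather than work with words, we choose the graph first and add up all of its tours. Our graphs have one vertex, and their edges are labeled by $Y$. We write $[G]$ for the sum of the words spelled by the tours of $G$. These sums span an algebra $\Gamma(Y)$, and $\HH(A)$ is computed by a differential on $A\otimes\Gamma(Y)$. Two facts drive the proof:
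\begin{itemize}
\item The differential undoes a bypass. It trades an edge for a nonempty collection of edges of lower degree, at the cost of a coefficient in $A$.
\item When new edges are added to a graph, counting tours in two ways produces a binomial coefficient. If $q$ is a power of $p$ and there are already $q-1$ edges with a certain label, then adding between $1$ and $q-1$ more gives a coefficient divisible by $p$.
\end{itemize}

\noindent So we start with a graph in which every label of degree at most $n$ is saturated in this sense. Its sum of tours is a cycle. If we now add edges of degree slightly above $n$, the differential can only move them among themselves, since any descent to degree $n$ or below is annihilated.

\subsection{Calculations}
\noindent Suppose we add $m$ edges with degrees in a window $(n,n+j]$. The number of ways to do so depends on $D(n+j)$, which is large. The proportion lost by imposing the cycle condition depends only on the width $j$. Writing $a=\dim A$, the precise statement is:

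\begin{theorem*}[\ref{ThmCount}]
Let $1\leq j\leq n$ and $m\geq 1$, and set $N=2pn^2D(n)+2nm$. Then $$\sum_{i\leq N}\dim\HH^i(A)\geq p^{-a^j}\binom{D(n+j)-D(n)}{m}.$$
\end{theorem*}

\noindent We will take $j$ to be a small fixed fraction of $n$, and $m$ a little larger than $D(n)$. Then each added edge costs at most $2n$ in degree and contributes a factor which is exponential in $n$. This yields the main result.

\begin{theorem*}[\ref{MainThm}]
Let $X$ be a simply connected, rationally hyperbolic finite complex. There is a constant $c>0$ such that, for every sufficiently large prime $p$, $$\sum_{i\leq N}\dim H_i(LX;\F_p)\geq e^{cN}$$ for all sufficiently large $N$.
\end{theorem*}

\begin{theorem*}[\ref{ThmGeo}]
Let $M$ be a closed manifold with finite fundamental group, whose universal cover is rationally hyperbolic. For every bumpy metric on $M$, there is $\gamma>0$ such that $\mathcal{N}(T)\geq e^{\gamma T}$ for all large $T$.
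\end{theorem*}

\subsection{Organization}
\noindent Section 2 sets up the algebra of tours. Section 3 constructs the small model of the Hochschild complex. That model is not new, but we need a few precise properties of it in characteristic $p$, so we include proofs.

Saturated graphs appear in Section 4, and Theorem \ref{ThmCount} is proved in Section 5. In Section 6, we pass from spaces to algebras and estimate $D(n)$. The main theorems follow in Section 7.

\subsection{Acknowledgments}
\noindent The language of graphs and tours comes from \cite{Berman}, although no theorem of that paper is needed as an input. Multiplying by a product of generators in order to absorb a differential is the idea of Vigu\'e-Poirrier and Sullivan \cite{VS}, who use finitely many exterior generators. Divided power models go back to Tate \cite{Tate}, and were applied to free loop spaces in \cite{HV}. The minimality statement in Lemma \ref{LemDiag} is a form of a theorem of Gulliksen and Schoeller, and Lemma \ref{LemUpper} adapts a standard estimate for Betti numbers over Artinian rings; see \cite{Avramov} for both. Commutative models at large primes are due to Anick \cite{Anick}, and minimal models over subrings of $\Q$ to Halperin \cite{Halperin}.

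To our knowledge, the new ingredients are the saturation of the even generators, the fixed vector count, and the way the two are combined.

\subsection{Not included in this paper}
\noindent We do not settle Question \ref{Q2} itself. Our cycles use characteristic $p$ in an essential way, and they may come from torsion in integral homology. Corollary \ref{CorTors} records what does follow about rational coefficients.

We also say nothing about small primes, or about metrics which are not bumpy, for which Gromov's conjecture is sometimes stated as well. We make no attempt to find the best constant $c$.

\subsection{Notation}\label{SNot}
\noindent Gradings are cohomological, signs follow the Koszul rule, and `dga' means differential graded algebra. A \emph{small algebra} over a field $k$ is a finite-dimensional graded-commutative dga $A$ with $A^0=k$ and $A^1=0$. Its augmentation ideal is $\mm=A^{\geq 2}$. We write $\Lambda V$ for the free graded-commutative algebra on $V$, and a superscript $+$ for the part of positive degree.

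The Hochschild homology of a dga $C$ is $\HH(C)=\Tor^{C\otimes C^{\text{op}}}(C,C)$, and $\HH^i(C)$ is its part of cohomological degree $i$. If $X$ is a simply connected finite complex and $C=C^\ast(X;k)$, then $$H^\ast(LX;k)\cong\HH(C),\qquad H^\ast(\Omega X;k)\cong\Tor^C(k,k).$$ The first isomorphism is due to Jones \cite{Jones} and the second to Eilenberg and Moore. Both right-hand sides are invariant under quasi-isomorphisms of augmented dgas.

In Sections 2--5, $k$ is a field of odd characteristic $p$.

\section{The algebra of tours}
\noindent This section fixes the combinatorial language. Let $Y$ be an ordered set, graded in positive degrees and finite in each degree. Write $kY$ for the graded vector space with basis $Y$.

\begin{definition}
A \emph{graph} $G$ is a finite directed multigraph with one vertex, whose edges are labeled by elements of $Y$, and in which no label of odd degree is used twice. We write $G(y)$ for the number of edges labeled $y$. The \emph{degree} of $G$ is $|G|=\sum_yG(y)|y|$.

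A \emph{tour} of $G$ is a total ordering of its edges, that is, an Eulerian tour with a chosen starting point. It \emph{spells} a word in $Y$, which we regard as an element of the tensor algebra on $kY$, multiplied by the Koszul sign of a permutation that sorts it. We write $[G]$ for the sum of the distinct signed words spelled by tours of $G$.
\end{definition}

\noindent Let $\Gamma(Y)$ be the span of the elements $[G]$, and let $\Gamma_m(Y)$ be the span of those with $m$ edges. Then $\Gamma_m(Y)$ is exactly the space of graded-symmetric tensors in $(kY)^{\otimes m}$. As in \cite{Berman}, $G\otimes H$ denotes the graph whose edges are those of $G$ together with those of $H$.

We give the tensor algebra its shuffle product, which is associative and graded-commutative.

\begin{lemma}\label{LemTwoWays}
If $G$ and $H$ share an odd label, then $[G][H]=0$. Otherwise, $$[G][H]=\pm\prod_{y\in Y}\binom{G(y)+H(y)}{G(y)}\,[G\otimes H].$$
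\end{lemma}

\begin{proof}
The terms of the product can be listed in two ways:
\begin{itemize}
\item choose a word spelled by $G$, a word spelled by $H$, and an interleaving of the two;
\item choose a word using each label $y$ exactly $G(y)+H(y)$ times, and then choose which $G(y)$ of these occurrences come from $G$.
\end{itemize}
In the second description, the choice at an even label does not affect the sign, and the two choices at a shared odd label have opposite signs. If no odd label is shared, each word carries its Koszul sign, times the fixed sign that sorts the labels of $G$ followed by those of $H$.
\end{proof}

\noindent Write $y^{(r)}$ for $[G]$ when $G$ consists of $r$ edges labeled $y$. In general $[G]=\prod_yy^{(G(y))}$, so $\Gamma(Y)$ is an exterior algebra on the odd labels tensored with a divided power algebra on the even ones.

Throughout, derivations and differentials on algebras containing $\Gamma(Y)$ are required to satisfy $$\theta(y^{(r)})=\theta(y)\,y^{(r-1)}.$$ Hence a derivation of $\Gamma(Y)$ is determined by its values on $Y$.

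If $\tau$ is a homogeneous endomorphism of $kY$, let $\rho(\tau)$ be the operator on words which applies $\tau$ to one letter at a time and adds up the results.

\begin{lemma}\label{LemLinear}
The operator $\rho(\tau)$ preserves each $\Gamma_m(Y)$, and is the derivation of $\Gamma(Y)$ which extends $\tau$. Moreover:
\begin{enumerate}
\item $[\rho(\tau),\rho(\tau')]=\rho([\tau,\tau'])$, where the brackets are graded commutators;
\item $\rho(\tau)^p=\rho(\tau^p)$ if $\tau$ is even, and $\rho(\tau)^2=\rho(\tau^2)$ if $\tau$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
On words of length $m$, we have $\rho(\tau)=\tau_{(1)}+\cdots+\tau_{(m)}$, where $\tau_{(i)}$ acts on the $i$th letter. This sum commutes with permutations and is a derivation for the shuffle product. It sends $y^{(r)}=y\otimes\cdots\otimes y$ to the shuffle product of $\tau(y)$ and $y^{(r-1)}$.

Operators acting on different letters commute in the graded sense, which gives (1). For (2), the $\tau_{(i)}$ commute with one another if $\tau$ is even, so the $p$th power of their sum is the sum of their $p$th powers. If $\tau$ is odd, they anticommute.
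\end{proof}

\section{The Hochschild complex}
\noindent Fix a small algebra $A$ over $k$. Our goal here is to describe $\HH(A)$ in terms of graphs.

Choose a \emph{minimal model} of $A$. This is a quasi-isomorphism $$\phi:B=(\Lambda V,d)\rightarrow A,$$ where $V=V^{\geq 2}$ is finite-dimensional in each degree and $dV\subseteq\Lambda^{\geq 2}V$. The usual construction (\cite{FHT}, \S 12) works in odd characteristic: having chosen $V^{<n}$, one adjoins generators of degree $n$ to hit the cokernel of $H^n(\phi)$ and to kill the kernel of $H^{n+1}(\phi)$.

Let $v_1,v_2,\ldots$ be a homogeneous basis of $V$, listed in order of degree. Put $$Y=\{y_1,y_2,\ldots\},\quad |y_i|=|v_i|-1,\qquad D(n)=\#\{y\in Y:|y|\leq n\}.$$

\begin{proposition}\label{PropModel}
The graded algebra $A\otimes\Gamma(Y)$ has two differentials $\partial$ and $\partial'$, each extending the differential of $A$, such that:
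\begin{enumerate}
\item $\partial y\in\mm\otimes\Gamma(Y)^+$ for all $y\in Y$, and the cohomology of $\partial$ is $\HH(A)$;
\item $\partial' y\in\mm\otimes\Gamma(Y)$ for all $y\in Y$, and the cohomology of $\partial'$ is $k$.
\end{enumerate}
In particular, $\Gamma(Y)\cong\Tor^A(k,k)$ as graded vector spaces.
\end{proposition}

\noindent Both differentials come from one resolution. Set $P=B\otimes B\otimes\Gamma(Y)$, and write $v'$ and $v''$ for the two copies of $v\in V$. Let $\mu:P\rightarrow B$ be the algebra map which multiplies the first two factors and kills $\Gamma(Y)^+$.

\begin{lemma}\label{LemDiag}
There is a differential on $P$, extending that of $B\otimes B$, for which $\mu$ is a quasi-isomorphism and $$\partial y_i=v_i'-v_i''-\xi_i.$$ Here $\xi_i$ involves only variables of index less than $i$, and it lies both in $\ker\mu$ and in $(B\otimes B)^+\otimes\Gamma(Y)$.
\end{lemma}

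\begin{proof}[Proof of lemma]
Let $B_i\subseteq B$ and $P_i\subseteq P$ be the subalgebras involving only indices at most $i$. Suppose the differential has been built on $P_{i-1}$, with $P_{i-1}\rightarrow B_{i-1}$ a quasi-isomorphism. This map is surjective, so its kernel is acyclic. Hence the cocycle $(dv_i)'-(dv_i)''$ is equal to $\partial\xi_i$ for some $\xi_i$ in the kernel. Put $u=v_i'-v_i''-\xi_i$, which is a cocycle, and define $\partial y_i=u$.

Using $u$ as a generator in place of $v_i'$, we obtain an isomorphism of dgas $$P_i\cong\big(P_{i-1}\otimes\Lambda(v_i'')\big)\otimes\big(\Lambda(u)\otimes\Gamma(y_i)\big).$$ The second factor has cohomology $k$. Indeed, its differential is $y_i^{(r)}\mapsto uy_i^{(r-1)}$ if $y_i$ is even, and $u^ry_i\mapsto u^{r+1}$ if $y_i$ is odd. The first factor maps to $B_i$ by a quasi-isomorphism, as one sees by filtering by powers of $v_i''$. Therefore $P_i\rightarrow B_i$ is a quasi-isomorphism.

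It remains to check that the component $f$ of $\xi_i$ in $1\otimes 1\otimes\Gamma(Y)$ vanishes. We may assume this for smaller indices. Set all $v''$ equal to zero, and work in the quotient $B_{i-1}\otimes\Gamma(y_1,\ldots,y_{i-1})$. By induction and the minimality of $B$, the differential of this quotient strictly raises word length in $V$. The image of $\partial\xi_i$ is $dv_i$, which has no part of word length one. So $\partial f$ has no part of word length one.

Suppose $f\neq 0$. It has positive degree, so it involves a last variable $y_l$. Write $f=\sum_ry_l^{(r)}f_r$, where the $f_r$ involve only earlier variables. The generator $v_l$ does not occur in $\partial y_{l'}$ for $l'<l$, and it occurs in $\partial y_l$ only as the term $v_l$. Thus the coefficient of $v_l$ in the length one part of $\partial f$ is $\sum_{r\geq 1}y_l^{(r-1)}f_r\neq 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropModel}]
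The algebra $(B\otimes B)^+$ starts in degree $2$. So the lemma shows that the differential of $P$ strictly lowers the degree of the $\Gamma(Y)$ factor of any element of $1\otimes 1\otimes\Gamma(Y)$. Hence $P$ is a semifree resolution of $B$ over $B\otimes B$.

For (1), take $A\otimes_{B\otimes B}P$, with both copies of $B$ acting on $A$ through $\phi$. Its cohomology is $\HH(B)\cong\HH(A)$. The differential of $y_i$ is the image of $-\xi_i$. This lies in $\mm\otimes\Gamma(Y)$ by the lemma, and it has no component in $A\otimes 1$ because $\mu(\xi_i)=0$.

For (2), take $A\otimes_BP\otimes_Bk$. Its cohomology is that of $A\otimes_B^{\mathbb{L}}k\simeq k$. It is a semifree resolution of $k$ over $A$ whose differential vanishes modulo $\mm$, which gives the last claim.
\end{proof}

\noindent Choose a homogeneous basis $\mathcal{E}$ of $\mm$. For $f\in\Gamma(Y)$, write $$\partial(1\otimes f)=\sum_{e\in\mathcal{E}}e\otimes\theta_e(f).$$

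\begin{corollary}\label{CorTheta}
Each $\theta_e$ is a derivation of $\Gamma(Y)$, of negative degree, and $\theta_e(y)$ is a linear combination of elements $[G]$ with $G$ nonempty and $|G|<|y|$. The common kernel of the $\theta_e$ embeds in $\HH(A)$ as a graded subspace.
\end{corollary}

\begin{proof}
The Leibniz rule for $\partial$ shows that $\theta_e$ is a derivation, of degree $1-|e|<0$. The description of $\theta_e(y)$ is Proposition \ref{PropModel}(1). If $f$ lies in the common kernel, then $1\otimes f$ is a cocycle. It is not a coboundary unless $f=0$, since every coboundary lies in $\mm\otimes\Gamma(Y)$.
\end{proof}

\section{Saturated graphs}
\noindent We now produce elements of this common kernel. Fix $n\geq 1$, and call a label \emph{short} if its degree is at most $n$. Let $q$ be the least power of $p$ with $q\geq 2n$, so that $q<2pn$.

\begin{definition}
The \emph{saturated graph} $S$ has one edge for each short odd label, $q-1$ edges for each short even label, and no other edges. We write $\delta=[S]$.
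\end{definition}

\noindent Note that
\begin{equation}\label{EqDeg}
|\delta|\leq 2pn^2D(n).
\end{equation}

\begin{lemma}\label{LemSat}
Let $G$ and $H$ be graphs with $|G|<2n$. If there is a short label $y$ with $G(y)>0$ and $H(y)=S(y)$, then $[G][H]=0$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{LemTwoWays}, which settles the case of odd $y$ at once. If $y$ is even, put $r=G(y)$, so that $0<r<q$. The coefficient in that lemma is a multiple of $$\binom{q-1+r}{r}=\frac{q}{r}\binom{q-1+r}{r-1},$$ and this is divisible by $p$ because $q$ does not divide $r$.
\end{proof}

\noindent Next fix $1\leq j\leq n$, and let $$Z=\{y\in Y:n<|y|\leq n+j\}.$$ For $z\in Z$, let $\tau_e(z)$ be the component of $\theta_e(z)$ in $kZ$. This defines endomorphisms $\tau_e$ of $kZ$, each of negative degree.

\begin{proposition}\label{PropSat}
For every $f\in\Gamma(Z)$ and $e\in\mathcal{E}$, $$\theta_e(\delta f)=\pm\delta\cdot\rho(\tau_e)(f).$$
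\end{proposition}

\begin{proof}
First we show that $\theta_e(\delta)=0$. For a short label $y$, let $S_y$ be $S$ with one edge labeled $y$ removed. By the Leibniz rule, $$\theta_e(\delta)=\sum_{|y|\leq n}\pm\theta_e(y)\,[S_y].$$ By Corollary \ref{CorTheta}, $\theta_e(y)$ is a combination of nonempty graphs $G$ with $|G|<|y|$. Such a graph contains a short label other than $y$, and that label has the same multiplicity in $S_y$ as in $S$. So $[G][S_y]=0$ by Lemma \ref{LemSat}.

Now let $z\in Z$. Then $\theta_e(z)$ is a combination of nonempty graphs $G$ with $|G|<|z|\leq 2n$. If $G$ contains a short label, then $\delta[G]=0$, again by Lemma \ref{LemSat}. If it does not, then $G$ has only one edge, and the label of that edge is in $Z$. Hence $\delta\,\theta_e(z)=\delta\,\tau_e(z)$.

By the Leibniz rule and Lemma \ref{LemLinear}, it follows that $\delta\,\theta_e(f)=\delta\,\rho(\tau_e)(f)$ for all $f\in\Gamma(Z)$. Together with $\theta_e(\delta)=0$, this proves the formula.
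\end{proof}

\noindent Multiplication by $\delta$ is injective on $\Gamma(Z)$, since no label in $Z$ is short. Thus we obtain the first result of the introduction.

\begin{corollary}\label{CorWarm}
For every $n\geq 1$, $$\sum_{i\leq 2pn^2D(n+1)}\dim\HH^i(A)\geq 2^{D(n+1)-D(n)}.$$
\end{corollary}

\begin{proof}
Take $j=1$. Then $Z$ lies in a single degree, so every $\tau_e$ is zero. By Corollary \ref{CorTheta}, the elements $\delta[G]$ are linearly independent in $\HH(A)$, where $G$ runs over the graphs with distinct labels taken from $Z$. The bound on their degrees follows from (\ref{EqDeg}).
\end{proof}

\section{Counting cycles}
\noindent For a wider window, the operators $\tau_e$ need not vanish, and we must estimate their common kernel. Recall that $a=\dim A$, so $\mathcal{E}$ has $a-1$ elements.

\begin{theorem}\label{ThmCount}
Let $A$ be a small algebra over a field of odd characteristic $p$. Let $1\leq j\leq n$ and $m\geq 1$, and set $N=2pn^2D(n)+2nm$. Then $$\sum_{i\leq N}\dim\HH^i(A)\geq p^{-a^j}\binom{D(n+j)-D(n)}{m}.$$
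\end{theorem}

\noindent What matters is that the factor $p^{-a^j}$ depends on neither $m$ nor the size of $Z$.

\begin{lemma}\label{LemFixed}
The common kernel of the operators $\rho(\tau_e)$ on $\Gamma_m(Z)$ has dimension at least $p^{-a^j}\dim\Gamma_m(Z)$.
\end{lemma}

\begin{proof}[Proof of lemma]
Let $\mathfrak{g}\subseteq\text{End}(kZ)$ be the span of all nonempty products of the $\tau_e$. Each $\tau_e$ lowers degree, and $Z$ occupies at most $j$ consecutive degrees, so any product of $j$ factors is zero. Hence $g=\dim\mathfrak{g}$ is at most $a^j$.

Choose a homogeneous basis $x_1,\ldots,x_g$ of $\mathfrak{g}$, ordered so that $$|x_1|\leq|x_2|\leq\cdots\leq|x_g|<0.$$ Let $E_i\subseteq\Gamma_m(Z)$ be the common kernel of $\rho(x_1),\ldots,\rho(x_i)$, with $E_0=\Gamma_m(Z)$.

The elements $[x_l,x_i]$, $x_i^2$ and $x_i^p$ lie in $\mathfrak{g}$ and have degree less than $|x_i|$. So they are in the span of $x_1,\ldots,x_{i-1}$. By Lemma \ref{LemLinear}(1), $\rho(x_i)$ preserves $E_{i-1}$. By Lemma \ref{LemLinear}(2), its $p$th power vanishes on $E_{i-1}$. An operator with $p$th power zero has Jordan blocks of size at most $p$, so $$\dim E_i\geq\tfrac{1}{p}\dim E_{i-1}.$$ Therefore $\dim E_g\geq p^{-g}\dim\Gamma_m(Z)$, and every $\rho(\tau_e)$ vanishes on $E_g$.
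\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCount}]
Let $E$ be the common kernel in the lemma, which is a graded subspace of $\Gamma_m(Z)$. By Proposition \ref{PropSat}, every $\theta_e$ vanishes on $\delta E$. By Corollary \ref{CorTheta}, $\delta E\cong E$ embeds in $\HH(A)$.

Elements of $\Gamma_m(Z)$ have degree at most $2nm$, so by (\ref{EqDeg}), $\delta E$ lies in degrees at most $N$. Finally, the graphs with $m$ distinct labels show that $$\dim\Gamma_m(Z)\geq\binom{\#Z}{m}=\binom{D(n+j)-D(n)}{m}.$$
\end{proof}

\section{Large primes}
\noindent To use Theorem \ref{ThmCount}, we need a small algebra, an upper bound for $D(n)$, and a lower bound for $D(n+j)$. This section supplies all three. Let $X$ be a simply connected, rationally hyperbolic finite complex. The one deep input is the following.

\begin{theorem}[F\'elix--Halperin--Thomas \cite{FHT82}, \cite{FHT09}]\label{ThmFHT}
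The limit $$\alpha=\lim_{n\to\infty}\frac{1}{n}\log\sum_{i\leq n}\rank\pi_i(X)$$ exists, and $0<\alpha<\infty$.
\end{theorem}

\noindent We begin by choosing one algebra which serves for almost all primes (compare \cite{Anick}).

\begin{lemma}\label{LemSpread}
There are a ring $R=\Z[1/\ell]$ and a commutative dga $A_R$, free of finite rank over $R$, with $A_R^0=R$ and $A_R^1=0$, such that:
\begin{enumerate}
\item $A_R\otimes\Q$ is quasi-isomorphic, as a commutative dga, to the Sullivan minimal model of $X$;
\item $A_R\otimes\F_p$ is quasi-isomorphic to $C^\ast(X;\F_p)$ as an augmented dga, for every prime $p$ not dividing $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $X$ is a finite simplicial complex, of dimension $h$. Divide the Sullivan minimal model by the acyclic ideal consisting of everything above degree $h$, together with a complement to the cocycles in degree $h$. The result is a small algebra $A_\Q$, quasi-isomorphic to $C^\ast(X;\Q)$ as an augmented dga (\cite{FHT}, \S 10).

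Choose $\ell$ so that the reduced cohomology $H=\tilde{H}^\ast(X;R)$ is free. Then $H$ is a deformation retract of the simplicial cochains $C^\ast(X,x_0;R)$. Homotopy transfer gives an $A_\infty$-structure on $H$ and an $A_\infty$-quasi-isomorphism $H\rightarrow C^\ast(X,x_0;R)$, both compatible with base change.

Over $\Q$, there is also an $A_\infty$-quasi-isomorphism $f:H\otimes\Q\rightarrow A_\Q^+$. Its component $f_r$ has degree $1-r$, and $H^{\otimes r}$ starts in degree $2r$. So $f_r=0$ for $r\geq h$, and $f$ involves only finitely many rational numbers. After enlarging $\ell$, we may therefore assume that $A_\Q$ has an $R$-form $A_R$, that $f$ is defined over $R$, and that $f_1$ is a quasi-isomorphism over $R$.

Reducing modulo $p$ gives $A_\infty$-quasi-isomorphisms from $H\otimes\F_p$ to both $C^\ast(X,x_0;\F_p)$ and $A_R^+\otimes\F_p$. Over a field, this implies that these two dgas are quasi-isomorphic \cite{Keller}. Adjoining units gives (2).
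\end{proof}

\noindent Fix $A_R$ from now on. Let $a$ be its rank and $h$ its top degree. For an odd prime $p$ not dividing $\ell$, we apply Section 3 to $A=A_R\otimes\F_p$, and write $D_p(n)$ for the resulting function $D(n)$.

\begin{proposition}\label{PropGrowth}
For every $\eta>0$ there is $p_0$ such that, for each prime $p\geq p_0$, $$e^{(\alpha-\eta)n}\leq D_p(n)\leq e^{(\alpha+\eta)n}$$ for all sufficiently large $n$.
\end{proposition}

\noindent We prove one lemma for each inequality.

\begin{lemma}\label{LemLower}
If $\phi:(\Lambda V,d)\rightarrow A$ is the minimal model over $\F_p$, then $\dim V^i\geq\rank\pi_i(X)$ for all $i$.
\end{lemma}

\begin{proof}
We lift the model to the $p$-adic integers. Let $\tilde{V}$ be a free graded $\Z_p$-module lifting $V$. Lift $d$ to a derivation $\tilde{d}$ of $\Lambda\tilde{V}$, and lift $\phi$ to an algebra map $\tilde{\phi}:\Lambda\tilde{V}\rightarrow A_R\otimes\Z_p$. Suppose that, for some $r\geq 1$, $$\tilde{d}^2=p^r\omega,\qquad\tilde{\phi}\tilde{d}-d_A\tilde{\phi}=p^r\psi.$$ Modulo $p$, we have $\omega\in\Der(B,B)$ and $\psi\in\Der(B,A)$, where $B=\Lambda V$ acts on $A$ through $\phi$. They satisfy $d\omega=\omega d$ and $d_A\psi+\psi d=\phi\omega$. That is, $(\omega,\psi)$ is a cocycle in the mapping cone of $$\phi_\ast:\Der(B,B)\rightarrow\Der(B,A).$$ Changing $\tilde{d}$ and $\tilde{\phi}$ on generators by multiples of $p^r$ changes this cocycle by an arbitrary coboundary.

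The map $\phi_\ast$ is a quasi-isomorphism. Indeed, $\Der(B,-)$ is the limit of the tower of surjections $\Der(B_i,-)$, and on successive kernels $\phi_\ast$ is a shift of $\phi$. So we can replace $r$ by $r+1$. In the limit we obtain a map of dgas $\tilde{\phi}$. It is a quasi-isomorphism modulo $p$, between complexes of finitely generated free $\Z_p$-modules, and hence a quasi-isomorphism.

Now tensor with $\Q_p$. Let $d_0$ be the linear part of $\tilde{d}$, and let $W$ be a complement to $\ker d_0$. Divide by the ideal generated by $W$ and $\tilde{d}W$. The quotient is free on $H(\tilde{V}\otimes\Q_p,d_0)$ and has decomposable differential. Filtering by word length shows that the quotient map is a quasi-isomorphism, since we are now in characteristic zero. Thus the quotient is the minimal model of $A_R\otimes\Q_p$. By Lemma \ref{LemSpread}(1) and the uniqueness of minimal models, $$\rank\pi_i(X)=\dim H^i(\tilde{V}\otimes\Q_p,d_0)\leq\dim V^i.$$
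\end{proof}

\noindent For the upper bound, put $$\beta_p(n)=\sum_{i\leq n}\dim H^i(\Omega X;\F_p),$$ and define $\beta_0(n)$ likewise with rational coefficients. By Proposition \ref{PropModel}, $\beta_p(n)$ is the dimension of $\Gamma(Y)^{\leq n}$. In particular, $D_p(n)\leq\beta_p(n)$.

\begin{lemma}\label{LemUpper}
For all $n\geq 1$ and $s\geq 0$, $$\beta_p(n+s)\leq 2a\,\beta_p(n+h)\,\beta_p(s).$$
\end{lemma}

\begin{proof}
Let $K=(A\otimes\Gamma(Y),\partial')$, the resolution of $\F_p$ from Proposition \ref{PropModel}(2). It has a dg submodule $K_n=A\otimes\Gamma(Y)^{\leq n}$, which lies in degrees at most $n+h$. The quotient $Q=K/K_n$ is semifree and lies in degrees greater than $n$. Moreover, $\F_p\otimes_AQ=\Gamma(Y)^{>n}$ has zero differential.

Since $K$ has no cohomology in positive degrees, $H^i(Q)\cong H^{i+1}(K_n)=0$ for $i\geq n+h$. Divide $Q$ by the acyclic submodule consisting of everything above degree $n+h$, together with a complement to the cocycles in degree $n+h$. This gives a quasi-isomorphic module $Q'$ with $\dim Q'\leq a\beta_p(n+h)$.

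The filtration of $Q'$ by degree has as its graded pieces sums of copies of $\F_p$, placed in degrees greater than $n$. Each copy contributes at most $\beta_p(s)$ dimensions to $\Tor^A(\F_p,Q')\cong\Gamma(Y)^{>n}$ in degrees at most $n+s$. Hence $$\beta_p(n+s)-\beta_p(n)\leq a\,\beta_p(n+h)\,\beta_p(s),$$ and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropGrowth}]
The lower bound follows from Lemma \ref{LemLower} and Theorem \ref{ThmFHT}.

By the Milnor--Moore theorem, the rational Poincar\'e series of $\Omega X$ is $$\prod_{i\text{ odd}}(1+t^i)^{\rank\pi_{i+1}(X)}\prod_{i\text{ even}}(1-t^i)^{-\rank\pi_{i+1}(X)}.$$ This converges for $0<t<e^{-\alpha}$, so $\limsup\frac{1}{n}\log\beta_0(n)\leq\alpha$. We can therefore fix $n_0$ with $$\frac{1}{n_0}\log\big(2a\beta_0(n_0+h)\big)<\alpha+\eta.$$ The integral homology of $\Omega X$ is finitely generated in each degree. So $\beta_p(n_0+h)=\beta_0(n_0+h)$ for all $p$ beyond some $p_0$, which we also take larger than $2$ and $\ell$. For such $p$, iterating Lemma \ref{LemUpper} gives $$D_p(n)\leq\beta_p(n)\leq\big(2a\beta_0(n_0+h)\big)^{\lceil n/n_0\rceil},$$ which is at most $e^{(\alpha+\eta)n}$ for large $n$.
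\end{proof}

\section{Exponential growth}
\noindent All that is left is to choose the parameters in Theorem \ref{ThmCount}. We keep the numbers $\alpha$ and $a$ from the last section, and set $$\kappa=\left\lceil\frac{\log a}{\alpha}\right\rceil\geq 1.$$ None of these depends on $p$.

\begin{theorem}\label{MainThm}
Let $X$ be a simply connected, rationally hyperbolic finite complex, and let $c=\alpha/(7\kappa)$. For every sufficiently large prime $p$, $$\sum_{i\leq N}\dim H_i(LX;\F_p)\geq e^{cN}$$ for all sufficiently large $N$.
\end{theorem}

\begin{proof}
Let $\eta=\alpha/(12\kappa+4)$, so that
\begin{equation}\label{EqEta}
(\alpha-\eta)(\kappa+1)=(\alpha+2\eta)\kappa+\tfrac{3}{4}\alpha.
\end{equation}
Fix a prime $p\geq p_0$ as in Proposition \ref{PropGrowth}, and write $D=D_p$. By Lemma \ref{LemSpread} and Section \ref{SNot}, $H^\ast(LX;\F_p)\cong\HH(A)$.

Given $N$, let $j$ be the largest integer with $e^{(\alpha+2\eta)\kappa j}\leq N$, and put $$n=\kappa j,\qquad m=\left\lfloor\frac{N}{3n}\right\rfloor.$$ Then $j\to\infty$ as $N\to\infty$, and $$e^{(\alpha+2\eta)n}\leq N<e^{(\alpha+2\eta)(n+\kappa)}.$$ For all large $N$, the following hold:
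\begin{enumerate}
\item $m\geq 2pnD(n)$, because $D(n)\leq e^{(\alpha+\eta)n}$;
\item $m\geq a^j$, because $a^j\leq e^{\alpha n}$ by the choice of $\kappa$;
\item $m\leq e^{(\alpha+2\eta)n}$, because eventually $3n>e^{(\alpha+2\eta)\kappa}$;
\item $D(n+j)\geq e^{(\alpha+2\eta)n}e^{3\alpha j/4}$, by Proposition \ref{PropGrowth} and (\ref{EqEta}).
\end{enumerate}
From (3), (4) and the upper bound on $D(n)$, we get $$D(n+j)-D(n)\geq m\,(e^{3\alpha j/4}-1)\geq m\,e^{\alpha j/2}.$$ By (1), $2pn^2D(n)+2nm\leq 3nm\leq N$. So Theorem \ref{ThmCount}, together with (2) and the inequality $\binom{x}{m}\geq(x/m)^m$, gives $$\sum_{i\leq N}\dim H_i(LX;\F_p)\geq p^{-m}e^{\alpha jm/2}.$$ As $N\to\infty$, we have $jm/N\to 1/(3\kappa)$ and $m/N\to 0$. The logarithm of the right-hand side is therefore $(\alpha/(6\kappa)+o(1))N$, which eventually exceeds $cN$.
\end{proof}

\noindent We can now answer Question \ref{Q1}.

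\begin{theorem}\label{ThmGeo}
Let $M$ be a closed manifold with finite fundamental group, whose universal cover is rationally hyperbolic. For every bumpy metric on $M$, there is $\gamma>0$ such that $\mathcal{N}(T)\geq e^{\gamma T}$ for all large $T$.
\end{theorem}

\begin{proof}
If $M$ is simply connected, choose a prime $p$ for which Theorem \ref{MainThm} holds. Theorem \ref{ThmGromov} with $F=\F_p$ gives $\mathcal{N}(T)\geq\frac{u}{T}e^{c\lfloor vT\rfloor}$ for large $T$, so any $\gamma<cv$ will do.

In general, the metric lifts to a bumpy metric on the universal cover. A closed geodesic there projects to a closed geodesic of no greater length, and at most $|\pi_1(M)|$ geometrically distinct geodesics have the same projection.
\end{proof}

\noindent We close with two homological consequences. The first is a dichotomy.

\begin{corollary}
Let $X$ be a simply connected finite complex. For every sufficiently large prime $p$, the sum $\sum_{i\leq N}\dim H_i(LX;\F_p)$ is bounded by a polynomial in $N$ if $X$ is rationally elliptic, and grows exponentially otherwise.
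\end{corollary}

\begin{proof}
The hyperbolic case is Theorem \ref{MainThm}. If $X$ is elliptic, McGibbon and Wilkerson \cite{MW} showed that for almost all $p$, $\Omega X$ is $p$-locally a finite product of spheres and loop spaces of spheres. Its mod $p$ Betti numbers are then polynomially bounded. So are those of $LX$, by the Serre spectral sequence of $\Omega X\rightarrow LX\rightarrow X$.
\end{proof}

\noindent The second says that Question \ref{Q2} can only fail in the presence of a great deal of torsion. Let $t_i(p)$ be the number of cyclic summands in the $p$-primary torsion of $H_i(LX;\Z)$.

\begin{corollary}\label{CorTors}
If $X$ is a simply connected, rationally hyperbolic finite complex and $p$ is sufficiently large, then for all large $N$, $$\sum_{i\leq N}\dim H_i(LX;\Q)+2\sum_{i\leq N}t_i(p)\geq e^{cN}.$$
\end{corollary}

\begin{proof}
By the universal coefficient theorem, $$\dim H_i(LX;\F_p)=\dim H_i(LX;\Q)+t_i(p)+t_{i-1}(p).$$ Sum over $i\leq N$ and apply Theorem \ref{MainThm}.
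\end{proof}

\begin{thebibliography}{99}
\bibitem{Anick} D. Anick, \emph{Hopf algebras up to homotopy}, J. Amer. Math. Soc. 2 (1989), 417--453.
\bibitem{Anosov} D. V. Anosov, \emph{On generic properties of closed geodesics}, Math. USSR-Izv. 21 (1983), 1--29.
\bibitem{Avramov} L. Avramov, \emph{Infinite free resolutions}, in: Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.
\bibitem{BZ} W. Ballmann and W. Ziller, \emph{On the number of closed geodesics on a compact Riemannian manifold}, Duke Math. J. 49 (1982), 629--632.
\bibitem{Berman} J. D. Berman, \emph{THH and traces of enriched categories}, arXiv preprint, November 2019.
\bibitem{Contreras} G. Contreras, \emph{Geodesic flows with positive topological entropy, twist maps and hyperbolicity}, Ann. of Math. 172 (2010), 761--808.
\bibitem{FHT82} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{The homotopy Lie algebra for finite complexes}, Publ. Math. IH\'ES 56 (1982), 179--202.
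\bibitem{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Graduate Texts in Mathematics 205, Springer, 2001.
\bibitem{FHT09} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Exponential growth and an asymptotic formula for the ranks of homotopy groups of a finite 1-connected complex}, Ann. of Math. 170 (2009), 443--464.
\bibitem{FHT13} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{On the growth of the homology of a free loop space}, Pure Appl. Math. Q. 9 (2013), 167--187.
\bibitem{FOT} Y. F\'elix, J. Oprea and D. Tanr\'e, \emph{Algebraic models in geometry}, Oxford University Press, 2008.
\bibitem{Gromov} M. Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. 13 (1978), 303--310.
\bibitem{Halperin} S. Halperin, \emph{Universal enveloping algebras and loop space homology}, J. Pure Appl. Algebra 83 (1992), 237--282.
\bibitem{HV} S. Halperin and M. Vigu\'e-Poirrier, \emph{The homology of a free loop space}, Pacific J. Math. 147 (1991), 311--324.
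\bibitem{HT} R. Huang and S. Theriault, \emph{Exponential growth in the rational homology of free loop spaces and in torsion homotopy groups}, Ann. Inst. Fourier 74 (2024).
\bibitem{Jones} J. D. S. Jones, \emph{Cyclic homology and equivariant homology}, Invent. Math. 87 (1987), 403--423.
\bibitem{Keller} B. Keller, \emph{Introduction to $A$-infinity algebras and modules}, Homology Homotopy Appl. 3 (2001), 1--35.
\bibitem{L1} P. Lambrechts, \emph{The Betti numbers of the free loop space of a connected sum}, J. London Math. Soc. 64 (2001), 205--228.
\bibitem{L2} P. Lambrechts, \emph{On the Betti numbers of the free loop space of a coformal space}, J. Pure Appl. Algebra 161 (2001), 177--192.
\bibitem{MW} C. McGibbon and C. Wilkerson, \emph{Loop spaces of finite complexes at large primes}, Proc. Amer. Math. Soc. 96 (1986), 698--702.
\bibitem{Tate} J. Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957), 14--27.
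\bibitem{VP} M. Vigu\'e-Poirrier, \emph{Homotopie rationnelle et croissance du nombre de g\'eod\'esiques ferm\'ees}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984), 413--431.
\bibitem{VS} M. Vigu\'e-Poirrier and D. Sullivan, \emph{The homology theory of the closed geodesic problem}, J. Differential Geom. 11 (1976), 633--644.
\end{thebibliography}

\end{document}
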